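\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}
\usepackage{tikz}
\allowdisplaybreaks[1]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand\qbin[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}
\newcommand\ev[1]{\langle #1\rangle}
\newcommand\ket[1]{|#1\rangle}
\newcommand\HH{\mathcal H}
\newcommand\CC{\mathcal C}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\pr{pr}
\title{Higher spin Razumov--Stroganov correspondence}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We formulate and prove a Razumov--Stroganov correspondence in arbitrary spin $\ell/2$. The distinguished eigenvector of the fused loop model at $q=-e^{i\pi/(\ell+2)}$ is shown to be an explicit sum of spin networks on the square grid, indexed by higher spin alternating sign matrices. For $\ell=1$ this is the theorem of Cantini and Sportiello. We also show that the corresponding eigenvalue is nondegenerate, and deduce a product formula for a positive weighted enumeration of higher spin alternating sign matrices.
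\end{abstract}
\maketitle

\section{Introduction}
In \cite{RS}, Razumov and Stroganov observed that the ground state entries of the $O(1)$ loop model in size $2n$ count Fully Packed Loop (FPL) configurations on the $n\times n$ grid, sorted by the connectivity of their boundary points. Their conjecture was proved by Cantini and Sportiello \cite{CS}, by means of Wieland's gyration \cite{Wie}. The $O(1)$ model is the spin $1/2$ member of a family. For every $\ell\ge1$, Zinn-Justin \cite{ZJ} defined a fused loop model of spin $\ell/2$, and found that at $q=-e^{\pm i\pi/(\ell+2)}$ its transfer matrix has an eigenvector $\Psi$ with eigenvalue $1$, whose sum rule is a Schur function. Fonseca and Zinn-Justin \cite{FZJ} then obtained $\Psi$ from a polynomial solution of the level $\ell$ quantum Knizhnik--Zamolodchikov ($q$KZ) equation.

The question behind this line of work, raised in \cite{ZJ}, is what $\Psi$ enumerates. Higher spin alternating sign matrices (ASMs) and FPLs were introduced by Behrend and Knight \cite{BK}, but to our knowledge no relation between them and $\Psi$ has been established, or even conjectured. In the present paper we prove that
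\[
\Psi=\sum_\Gamma w(\Gamma)\,\ev\Gamma\,\ket\Gamma
\]
for all $\ell$ and $n$ (theorem~\ref{thm:main}). Here $\Gamma$ is a higher spin FPL viewed as a spin network, $\ket\Gamma$ is its expansion in link patterns, $\ev\Gamma$ is its evaluation, and $w(\Gamma)$ is a product of explicit positive local weights. When $\ell=1$, both $w(\Gamma)$ and $\ev\Gamma$ equal $1$ and $\ket\Gamma$ is a single link pattern.

The proof does not use gyration. We superpose a black and a white network, and recognize their sum as an intertwiner for $U_q(\widehat{\mathfrak{sl}(4)})$. The Yang--Baxter equation then trades the transfer matrix of one colour for that of the other. At the root of unity the white network can be evaluated, and the white transfer matrix becomes a number.

Note that the $\mathfrak{sl}(4)$ integrability of the two-colour FPL model with $\ell=1$ is known \cite{DCN,JZJ}; a two-colour version of the correspondence for $\ell=1$ is the subject of \cite{Spo}. Pulling an auxiliary line across a planar lattice is an idea of Baxter \cite{Bax}, used for fishnet graphs in \cite{CKLMZ}. In spin one, a different twist leads to weighted ordinary ASMs \cite{Hag}.

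Also note that $\Psi$ is usually called the ground state. We characterize it by its eigenvalue, and do not prove that this eigenvalue is extremal in the loop model for $\ell>1$. In the full space of the spin chain, where extremality was conjectured in \cite[sect.~4.2]{FZJ}, we show that it can fail.

The paper is organized as follows. Section~\ref{sec:model} defines the model and the networks, and states the correspondence. In section~\ref{sec:vertex} we construct the $\mathfrak{sl}(4)$ vertex. Section~\ref{sec:exchange}, which is the main step, shows that the sum over networks is an eigenvector. Section~\ref{sec:applic} proves that its eigenvalue is nondegenerate and draws the consequences. The components of the vertex are computed in the appendix.

\section{Fused loops and fully packed networks}\label{sec:model}
\subsection{Temperley--Lieb calculus}
We follow \cite[ch.~9]{KL}. Set $[k]=(q^k-q^{-k})/(q-q^{-1})$. A closed loop has weight $\tau=-[2]$, and a crossing of two strands stands for $q^{1/2}+q^{-1/2}e$, with $e$ the Temperley--Lieb generator. A \emph{line $k$} is a bundle of $k$ strands carrying the Jones--Wenzl projector; when closed it has weight $\Delta_k=(-1)^k[k+1]$. We fix $\ell\ge1$ and write $\bar k=\ell-k$.

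A triple $(a,b,m)$ is \emph{admissible} if its sum $2p$ is even and it satisfies the triangle inequalities. There is then a planar trivalent vertex $Y^{ab}_m:m\to a\otimes b$, with mirror image $Y^m_{ab}$. Gluing the two gives
\[
\theta(a,b,m)=(-1)^p\,\frac{[p+1]!\,[p-a]!\,[p-b]!\,[p-m]!}{[a]!\,[b]!\,[m]!},
\]
so that $\hat Y^m_{ab}=\Delta_m\theta(a,b,m)^{-1}Y^m_{ab}$ is a left inverse of $Y^{ab}_m$. We need one tetrahedral network, with vertices $(a,b,m)$, $(\bar a,\bar b,m)$, $(a,\bar a,\ell)$, $(b,\bar b,\ell)$. The sum in \cite[sect.~9.11]{KL} has a single term in this case, and gives
\begin{equation}\label{eq:tet}
\mathrm{Tet}=\frac{\Delta_\ell}{\beta(a,b,m)},\qquad \beta(a,b,m):=\qbin{m}{(m+a-b)/2}=\beta(\bar a,\bar b,m).
\end{equation}

The \emph{combinatorial point} is
\[
q=-e^{i\gamma},\qquad\gamma=\pi/N,\qquad N=\ell+2
\]
(the case $q=-e^{-i\gamma}$ follows by complex conjugation). There $\Delta_k=\sin((k+1)\gamma)/\sin\gamma$, so $\Delta_{\bar k}=\Delta_k$, $\Delta_\ell=1$ and $\Delta_{\ell+1}=0$. Moreover $\theta(a,b,m)>0$ for admissible triples with $a+b+m\le2\ell$. The quotient $\CC$ of the diagram category by negligible morphisms is semisimple, with simple objects $0,\ldots,\ell$, and $k\otimes\ell\cong\bar k$ in $\CC$ \cite[ch.~XII]{Tur}. In the rest of this section we are at the combinatorial point.

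\subsection{The model}
Let $\HH$ be the space of diagrams in a disk with $2n$ outgoing lines $\ell$. It has a basis of \emph{fused link patterns}, i.e., planar pairings of the $2n\ell$ strands with no arc inside a line. For $y\in\HH$, let $\ev y$ be the number obtained by joining lines $2j-1$ and $2j$ outside the disk, for all $j$. As $\ell^{\otimes2n}\cong0$ in $\CC$, this is up to scale the only linear form on $\HH$ which factors through $\CC$; cf.\ \cite[thm.~1]{ZJ}.

The transfer matrix $T(x)$ surrounds the disk with a closed strand, which crosses the $j$th line by the combination
\begin{equation}\label{eq:plaq}
x\,q^{\ell+2}\,(\text{over})-z_j\,(\text{under}).
\end{equation}
The $T(x)$ commute with each other. Unless stated otherwise, $z_j=1$ for all $j$. Put $f(x)=\prod_j(x-z_j)$. In $\CC$ we have $1\otimes\ell\cong\ell-1$, and on this component $(\text{over})=q^{-\ell-2}(\text{under})$. Therefore
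\begin{equation}\label{eq:left}
\ev{T(x)y}=\tau f(x)\ev y .
\end{equation}

For $k\le\ell+1$, let $T_k(x)$ be the fused transfer matrix, in which the closed strand is replaced by a line $k$ whose strands have parameters $xq^2,\ldots,xq^{2k}$. Put
\[
t_k(x)=T_k(x)\Big/\prod_{r=1}^kf(xq^{2r}).
\]
Then $\ev{t_k(x)y}=\Delta_k\ev y$, and $t_\ell(x)$ is, up to a change of spectral parameter, the transfer matrix of \cite{ZJ} and \cite[sect.~4.3]{FZJ}. The homogeneous limit of the $q$KZ solution $\mathbf\Psi^{(0)}$ of \cite{FZJ} is a nonzero solution in $\HH$ of
\begin{equation}\label{eq:eig}
t_\ell(x)\Psi=\Psi\qquad\text{for all }x .
\end{equation}

\subsection{The correspondence}\label{sec:statement}
Consider the $n\times n$ square grid, together with its $4n$ external edges. A \emph{fully packed network} $\Gamma$ consists of:
\begin{itemize}
\item a label $k_e\in\{0,\ldots,\ell\}$ on each edge, such that the labels $a,b,c,d$ of the left, bottom, top and right edges of every vertex satisfy $a+b+c+d=2\ell$, and the external labels are alternately $\ell$ and $0$, starting with $\ell$ on the left of the northwest vertex;
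\item an integer $m$ at each vertex, such that $(a,b,m)$ and $(c,d,m)$ are admissible.
\end{itemize}
Note that $m\le\ell$, and that $a+b+m$ and $c+d+m$ are at most $2\ell$. We draw a line $k_e$ on each edge and resolve each vertex as
\[
\begin{tikzpicture}[baseline=-3pt,scale=0.8,thick]
\draw (-1,0) node[left]{$a$} -- (1,0) node[right]{$d$};
\draw (0,-1) node[below]{$b$} -- (0,1) node[above]{$c$};
\end{tikzpicture}
\quad\longrightarrow\quad
\begin{tikzpicture}[baseline=-3pt,scale=0.8,thick]
\draw (-1.2,-0.3) node[left]{$a$} -- (-0.3,-0.3) -- (-0.3,-1.2) node[below]{$b$};
\draw (1.2,0.3) node[right]{$d$} -- (0.3,0.3) -- (0.3,1.2) node[above]{$c$};
\draw (-0.3,-0.3) -- (0.3,0.3);
\node at (0.3,-0.25) {$m$};
\end{tikzpicture}
\quad=\ Y^{cd}_m\,Y^m_{ab}.
\]
The result is a vector $\ket\Gamma\in\HH$, whose evaluation is a real number denoted by $\ev\Gamma$. Finally, set
\[
w(\Gamma)=\prod_{\text{vertices}}\frac{\Delta_m}{\theta(a,b,m)\,\theta(c,d,m)}>0 .
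\]

\begin{theorem}\label{thm:main}
For all $\ell,n\ge1$, the space of solutions of \eqref{eq:eig} is one-dimensional, and is spanned by
\begin{equation}\label{eq:main}
\Psi=\sum_\Gamma w(\Gamma)\,\ev\Gamma\,\ket\Gamma ,
\end{equation}
where $\Gamma$ runs over fully packed networks of size $n$.
\end{theorem}
Until the theorem is proved, we denote the sum in \eqref{eq:main} by $F$.

If $\ell=1$, the edges labelled $1$ form an ordinary FPL, the $m$ are forced, and $\tau=w(\Gamma)=\ev\Gamma=1$. This is the statement of \cite{RS,CS}. If $n=2$, the inner edges have labels $k,\bar k,k,\bar k$, and $\ket\Gamma$ is a single link pattern $\pi_k$, with $w=1$ and $\ev{\pi_k}=1/\Delta_k$. Thus $\Psi=\sum_{k=0}^\ell\pi_k/\Delta_k$. In general the terms of \eqref{eq:main} may have signs.

The edge labellings are the higher spin FPLs of \cite{BK}. We recall their relation to matrices. Give the vertices checkerboard parities, the northwest one being even. Assign parities to edges so that the left and bottom edges of a vertex have the parity of that vertex, and its top and right edges have the opposite one. Define the \emph{charge} of an edge by $h_e=k_e$ if it is even, and $h_e=\bar k_e$ if it is odd. With obvious notation, the conditions on $k$ become
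\begin{equation}\label{eq:charge}
h_l+h_b=h_t+h_r,\qquad
h=\begin{cases}\ell&\text{on the left and top sides,}\\0&\text{on the bottom and right sides.}\end{cases}
\end{equation}
The numbers $h_l-h_r$ form a \emph{higher spin ASM}: an $n\times n$ integer matrix whose rows and columns sum to $\ell$, with all partial sums from either end nonnegative. This is a bijection.

\subsection{The fully nested component}
We read a network from southwest to northeast, as a morphism from the left and bottom sides (the \emph{inputs}) to the top and right sides (the \emph{outputs}). This identifies $\HH$ with $\mathrm{End}(\ell^{\otimes n})$. The identity is a fully nested link pattern. The next argument is a variant of the fixed edge argument of \cite{dG}.

\begin{lemma}\label{lem:nested}
The coefficient of the identity in $F$ is $1$, and $\ev F\ge1$.
\end{lemma}
\begin{proof}
Take a northwest--southeast diagonal of $n-j$ vertices. Inputs can be separated from outputs by cutting the lines $m$ of these vertices and $2j$ external edges, of which $j$ are labelled $\ell$. This cut meets $j\ell+\sum m$ strands, whereas the identity requires $n\ell$. So a network contributes only if $m=\ell$ at all vertices. Then $a+b=c+d=\ell$ everywhere, and the labels alternate between $\ell$ and $0$ along each zigzag path between two diagonals. There is exactly one such network. It is the identity, and has $w=\ev\Gamma=1$. Finally $\ev F=\sum_\Gamma w(\Gamma)\ev\Gamma^2\ge1$.
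\end{proof}

\section{Construction of the \texorpdfstring{$U_q(\mathfrak{sl}(4))$}{Uq(sl(4))} vertex}\label{sec:vertex}
Until section~\ref{sec:white}, $q$ is generic.

\subsection{The modules}
Let $U=U_q(\mathfrak{sl}(4))$, and let $V$ be its vector representation, with basis $v_1,\ldots,v_4$. The braiding $B$ of $U$-modules is $q^{-1/4}C$ on $V\otimes V$, where
\[
C(v_i\otimes v_j)=\begin{cases}q\,v_i\otimes v_i&i=j,\\ v_j\otimes v_i&i<j,\\ v_j\otimes v_i+(q-q^{-1})\,v_i\otimes v_j&i>j.\end{cases}
\]
We call \emph{black} the vectors $v_1,v_2$ and the copy of $U_q(\mathfrak{sl}(2))$ generated by $E_1,F_1$. We call \emph{white} the vectors $v_3,v_4$ and the copy generated by $E_3,F_3$. For each colour, intertwiners between tensor products of the spin $k/2$ modules $V_k$ are identified with Temperley--Lieb diagrams. The sign $\boxtimes$ separates a black factor from a white one.

Let $S^k$ be the degree $k$ part of the algebra with relations $v_jv_i=q\,v_iv_j$ ($i<j$), and let $S=S^\ell$. Let $S'$ be the same space as $S$, with the action twisted by the diagram automorphism $\sigma$ which exchanges the nodes $1$ and $3$. Writing monomials with the letters $v_1,v_2$ on the left, we get
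\[
S=\bigoplus_{h=0}^\ell V_h\boxtimes V_{\bar h},\qquad S'=\bigoplus_{h=0}^\ell V_{\bar h}\boxtimes V_h .
\]
In both modules the \emph{charge} $h$ is measured by the Cartan element $K_1K_2^2K_3$, which is fixed by $\sigma$.

\subsection{The vertex}
Let $W$ be the irreducible component of $S\otimes S$ with Young diagram $(\ell,\ell)$. Denote its inclusion by $\iota$ and the equivariant projection by $\pr$. The highest weight of $W$ is fixed by $\sigma$. Hence there is a unique linear map $s:W\to W$ which fixes the highest weight vector and satisfies $su=\sigma(u)s$ for all $u\in U$. The operator
\[
\Theta=\iota\circ s\circ\pr
\]
is an intertwiner $S\otimes S\to S'\otimes S'$, and also $S'\otimes S'\to S\otimes S$. We view its two inputs as the left and bottom edges of a vertex, and its two outputs as the top and right edges.

\begin{proposition}\label{prop:vertex}
In either case, the block of $\Theta$ from black labels $(a,b)$ to black labels $(c,d)$ vanishes unless $a+b+c+d=2\ell$, and is then
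\[
g\sum_m\frac{\beta(c,d,m)}{\beta(a,b,m)\,\Delta_m}\;\bigl(Y^{cd}_m\hat Y^m_{ab}\bigr)\boxtimes\bigl(Y^{\bar c\bar d}_m\hat Y^m_{\bar a\bar b}\bigr).
\]
Here $m$ is such that $(a,b,m)$ and $(c,d,m)$ are admissible, and in terms of charges
$g=(-q)^{h_l-h_r}q^{(h_l^2+h_b^2-h_t^2-h_r^2)/2}$.
\end{proposition}
The proof is given in appendix~\ref{app:vertex}.

\subsection{\texorpdfstring{$L$}{L}-operators}
For a $U$-module $X$, let $B^+=B_{V,X}$ and $B^-=B_{X,V}^{-1}$. These are the two maps $V\otimes X\to X\otimes V$ in which the auxiliary line $V$ passes over and under $X$. Put $J=(B^-)^{-1}B^+$. If $X$ is irreducible and its diagram has $D$ boxes, then $J$ acts by $q^{2r-D/2}$ on the component of $V\otimes X$ obtained by adding a box of content $r$. For $S=(\ell)$ and $S'=(\ell,\ell,\ell)$ there are two eigenvalues:
\begin{equation}\label{eq:lm}
\begin{aligned}
S&:\quad\lambda=q^{3\ell/2},&\mu&=q^{-\ell/2-2},\\
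S'&:\quad\lambda=q^{-3\ell/2-6},&\mu&=q^{\ell/2}.
\end{aligned}
\end{equation}
On $V\otimes W$ the eigenvalues are $q^\ell$ and $q^{-\ell-4}$. For either row of \eqref{eq:lm}, this is the pair $\{q^2\lambda\mu,\ \mu^2\}$.

We write $\propto$ for equality up to a scalar which is a signed monomial in $q^{1/4}$ and $x$ times a product of integer powers of binomials $1-q^jx$. Such a scalar stays finite and nonzero, for generic $x$, when $q$ is specialized. For $X=S$ or $S'$, define
\begin{equation}\label{eq:L}
L(x)=x\mu B^+-B^-,\qquad\text{so that}\qquad L(x)^{-1}\propto x\lambda\mu^2(B^+)^{-1}-(B^-)^{-1}.
\end{equation}
The second formula follows from $(J-\lambda)(J-\mu)=0$. The braid relations and $C-C^{-1}=q-q^{-1}$ give Jimbo's relation \cite{Jim} on $V\otimes V\otimes X$:
\begin{equation}\label{eq:RLL}
(1\otimes\check R)(L(x)\otimes1)(1\otimes L(x'))=(L(x')\otimes1)(1\otimes L(x))(\check R\otimes1),
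\end{equation}
where $\check R=xC-x'C^{-1}$. On a tensor product, we write $L_j$ for the crossing with the $j$th factor.

\begin{lemma}\label{lem:pull}
$L_2(x)L_1(xq^{-2})\,(1\otimes\Theta)\propto(\Theta\otimes1)\,L_2(xq^{-2})L_1(x)$.
\end{lemma}
\begin{proof}
Put $L_W=xq^{-2}B^+-B^-$ on $V\otimes W$. It commutes with isomorphisms of $U$-modules, and $s$ is such an isomorphism between $W\subset S\otimes S$ and $W\subset S'\otimes S'$. So it suffices to show, for $X=S$ and $X=S'$, that
\begin{align*}
(\pr\otimes1)\,L_2(xq^{-2})L_1(x)&=(x\mu^2-1)\,L_W\,(1\otimes\pr),\\
L_2(x)L_1(xq^{-2})\,(1\otimes\iota)&=(x\mu^2-1)\,(\iota\otimes1)\,L_W .
\end{align*}
On $V\otimes X\otimes X$ we have
\[
L_2(x_2)L_1(x_1)=B^-_2B^-_1\,(x_2\mu J_2-1)(x_1\mu J_1-1).
\]
Here $J_1$ is $J$ for the first factor, and $J_2$ is a conjugate of $J$ for the second, such that $J_2J_1$ is $J$ for the module $X\otimes X$.

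Take $(x_1,x_2)=(x,xq^{-2})$, and project the product of the two brackets onto a component of $V\otimes W$. On the component with eigenvalue $q^2\lambda\mu$, the operator $J_2$ can be replaced by $q^2\lambda\mu J_1^{-1}=q^2(\lambda+\mu-J_1)$. The product becomes $(x\mu^2-1)(x\lambda\mu-1)$. By Pieri's rule, the component with eigenvalue $\mu^2$ does not occur in the tensor product of $X$ with the $\lambda$-eigenspace of $J_1$. On it we thus have $J_1=J_2=\mu$, and the product becomes $(x\mu^2-1)(xq^{-2}\mu^2-1)$. In both cases the result is $(x\mu^2-1)(xq^{-2}J-1)$, which proves the first identity.

For the second, take $(x_1,x_2)=(xq^{-2},x)$ and restrict to $V\otimes W$. The same computation applies, with $J_1$ replaced by $q^2(\lambda+\mu-J_2)$ on the first component.
\end{proof}

\section{Exchange of black and white transfer matrices}\label{sec:exchange}
\subsection{The lattice}
Put $S$ on the even edges of the grid, $S'$ on the odd edges, and $\Theta$ on every vertex. This defines an operator $Z$ from the tensor product of the $2n$ inputs to that of the $2n$ outputs. Let $G$ be the block of $Z$ with boundary charges \eqref{eq:charge}. In it, the external edges are alternately a black line $\ell$ and a white line $\ell$, so $G\in\HH\boxtimes\HH$.

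The product over the grid of the factors $g$ of proposition~\ref{prop:vertex} telescopes to a constant. Hence
\begin{equation}\label{eq:G}
G\propto\sum_\Gamma\ \prod_{\text{vertices}}\frac{\beta(c,d,m)}{\beta(a,b,m)\,\Delta_m}\ \hat\Gamma\boxtimes\hat\Gamma^\circ .
\end{equation}
Here $\hat\Gamma$ is the network $\Gamma$ built from the vertices $Y^{cd}_m\hat Y^m_{ab}$, and $\hat\Gamma^\circ$ is obtained from it by replacing every edge label $k$ by $\bar k$, with the same $m$.

Let $M_{\rm in}(x)$ be the monodromy of an auxiliary line $V$ which crosses the inputs from the northwest to the southeast corner. It crosses horizontal edges by $L(x)$ and vertical edges by $L(xq^{-2})$. Define $M_{\rm out}(x)$ in the same way for the outputs. Applying lemma~\ref{lem:pull} at each vertex, we find
\begin{equation}\label{eq:pull}
M_{\rm out}(x)(1\otimes Z)\propto(Z\otimes1)M_{\rm in}(x).
\end{equation}

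\subsection{The two-colour identity}
\begin{proposition}\label{prop:bw}
We have $(T(x)\boxtimes1)\,G\propto(1\boxtimes T^\circ(x))\,G$. Here $T^\circ(x)$ surrounds the disk with a closed white strand, which crosses each white line by a combination of over- and undercrossing, with coefficients that are Laurent polynomials in $x$ and $q^{1/4}$.
\end{proposition}
\begin{proof}
Let $P_\bullet$ and $P_\circ$ be the projectors of $V$ onto its black and white parts. Let $\tr_\bullet$ be the partial trace over a leftmost factor $V$ with weights $(q^{-1},q,0,0)$. Let $\tr_\circ$ be the partial trace over a rightmost factor $V$ with weights $(0,0,q,q^{-1})$. Up to sign, they close a black strand on the left and a white strand on the right. From the diagonal entries of $C^{\pm1}$ we get
\begin{align*}
\tr_\bullet\check R&=(xq^2-x'q^{-2})P_\bullet+x'(q^2-q^{-2})P_\circ,\\
\tr_\circ\check R&=(xq^2-x'q^{-2})P_\circ+x'(q^2-q^{-2})P_\bullet .
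\end{align*}
Choose $x'=xq^4$, so that the first terms vanish. The relation \eqref{eq:RLL} holds for $M=M_{\rm in}$, and can be rewritten as
\[
(M(x')^{-1}\otimes1)(1\otimes\check R)(M(x)\otimes1)=(1\otimes M(x))(\check R\otimes1)(1\otimes M(x')^{-1}).
\]
Applying both partial traces gives
\[
\tr_\bullet\bigl[M(x')^{-1}(1\otimes P_\bullet)M(x)\bigr]=\tr_\circ\bigl[M(x)(P_\circ\otimes1)M(x')^{-1}\bigr].
\]
Multiply on the left by $Z$ and use \eqref{eq:pull}:
\begin{equation}\label{eq:key}
\tr_\bullet\bigl[M_{\rm out}(x')^{-1}(Z\otimes P_\bullet)M_{\rm in}(x)\bigr]\propto\tr_\circ\bigl[M_{\rm out}(x)(P_\circ\otimes Z)M_{\rm in}(x')^{-1}\bigr].
\end{equation}
On each side of \eqref{eq:key}, the auxiliary line now encircles the grid. Its colour is prescribed at the northwest and southeast corners.

We take the block of \eqref{eq:key} with boundary charges \eqref{eq:charge}. When the auxiliary line turns from black to white, it raises by one the charge of the edge that it crosses; when it turns from white to black, it lowers that charge. Since $0\le h\le\ell$, it cannot turn white along the left or the right side, and it cannot turn black along the bottom or the top side.

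In the first member of \eqref{eq:key}, the two halves of the line run along (left, bottom) and (right, top), in that order, and start and end black. So the line is black throughout. In the second member they run along (bottom, left) and (top, right), and start and end white. So the line is white throughout. In both cases no charge is modified, and $Z$ can be replaced by $G$.

It remains to identify the crossings. The operators $B^\pm$ are block triangular in the colour of the auxiliary line, and their diagonal blocks are the braidings of the Levi subalgebra. On an edge of charge $h$, the black block of $B^\pm$ is $q^{\pm(2h-\ell)/4}$ times the over- or undercrossing of a black strand with the black line of that edge. The white block is similar, with the opposite exponent. This shows that the second member has the stated form.

In the first member, the external edges with black label $0$ contribute scalars. By \eqref{eq:lm} and \eqref{eq:L}, the others are crossed by a multiple of $\xi\,(\text{over})-(\text{under})$, with $\xi$ as follows:
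\[
\begin{array}{l|c|c|l|l}
\text{side}&\text{module}&h&\text{operator}&\xi\\\hline
\text{left}&S&\ell&L(x)&x\mu q^{\ell/2}=xq^{-2}\\
\text{bottom}&S'&0&L(xq^{-2})&xq^{-2}\mu q^{-\ell/2}=xq^{-2}\\
\text{right}&S'&0&L(x')^{-1}&x'\lambda\mu^2q^{\ell/2}=x'q^{-6}\\
\text{top}&S&\ell&L(x'q^{-2})^{-1}&x'q^{-2}\lambda\mu^2q^{-\ell/2}=x'q^{-6}
\end{array}
\]
As $x'=xq^4$, the four values agree. The first member is therefore proportional to $(T(xq^{-\ell-4})\boxtimes1)G$, and we conclude by rescaling $x$.
\end{proof}

\subsection{Evaluation of the white network}\label{sec:white}
In the basis of link patterns, the sum \eqref{eq:G} only has denominators $[k]$ with $k\le\ell+1$. Thus proposition~\ref{prop:bw} specializes to the combinatorial point, where we remain from now on.

\begin{lemma}\label{lem:white}
The evaluation $(1\boxtimes\ev\cdot)\,G$ is a nonzero multiple of $F$.
\end{lemma}
\begin{proof}
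We work in $\CC$, where $Y^{k\ell}_{\bar k}:\bar k\to k\otimes\ell$ is an isomorphism. For a sequence of labels, apply it to each factor, and move the new lines $\ell$ to the right over the other lines. This gives an isomorphism
\[
\Xi:\bar k_1\otimes\cdots\otimes\bar k_r\to k_1\otimes\cdots\otimes k_r\otimes\ell^{\otimes r}.
\]
The cup $\cup:0\to\ell\otimes\ell$ is an isomorphism with inverse the cap $\cap$, and the space of morphisms $m\to a\otimes b$ is one-dimensional. Hence for some nonzero scalar $\nu=\nu(a,b,m)$,
\[
\Xi\,Y^{\bar a\bar b}_m=\nu\;Y^{ab}_m\otimes\cup,\qquad \hat Y^m_{\bar a\bar b}\,\Xi^{-1}=\nu^{-1}\,\hat Y^m_{ab}\otimes\cap .
\]
To compute $\nu$, compose the first equality with $Y^m_{ab}\otimes\cap$ and close the line $m$. The right-hand side gives $\nu\,\theta(a,b,m)$. The left-hand side is the tetrahedron \eqref{eq:tet}, with a half twist of the legs $b$ and $\ell$ at the vertex $(b,\bar b,\ell)$. By \cite[sect.~9.9]{KL} this twist is a factor $\zeta^b$, where $\zeta=-q^{\pm N/2}$, so that $\zeta^4=1$. Thus
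\[
\nu(a,b,m)=\frac{\zeta^b}{\beta(a,b,m)\,\theta(a,b,m)} .
\]

Now write $\hat\Gamma^\circ$ as a composition of its $n^2$ vertices, each acting on two of $2n$ lines, and insert $\Xi^{-1}\Xi$ between any two of them. By naturality of the braiding,
\[
\Xi\,\hat\Gamma^\circ\,\Xi^{-1}=\prod_{\text{vertices}}\frac{\nu(c,d,m)}{\nu(a,b,m)}\ \hat\Gamma\otimes\mathrm{id}_{\ell^{\otimes2n}} .
\]
The two $\Xi$ here do not depend on $\Gamma$, and both networks lie in one-dimensional spaces. So, up to a nonzero constant independent of $\Gamma$,
\[
\ev{\hat\Gamma^\circ}=\ev{\hat\Gamma}\prod_{\text{vertices}}\zeta^{d-b}\,\frac{\beta(a,b,m)\,\theta(a,b,m)}{\beta(c,d,m)\,\theta(c,d,m)} .
\]

The phase is constant too. Indeed, summing $a+b+c+d=2\ell$ over the vertices shows that $\sum(b+d)$ is fixed, so $\sum(d-b)$ is a constant minus $2\sum b$. The parity of $\sum b$ is determined by $\sum h_b$, which is fixed row by row because of \eqref{eq:charge}.

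On substitution in \eqref{eq:G}, the factors $\beta$ cancel. Since $\hat\Gamma$ is $\ket\Gamma$ multiplied by $\prod\Delta_m/\theta(a,b,m)$, each vertex is left with the weight
\[
\frac1{\Delta_m}\cdot\frac{\theta(a,b,m)}{\theta(c,d,m)}\cdot\frac{\Delta_m^2}{\theta(a,b,m)^2}=\frac{\Delta_m}{\theta(a,b,m)\,\theta(c,d,m)} .\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:eigen}
$T(x)F=\tau f(x)F$ for all $x$.
\end{proposition}
\begin{proof}
As in the derivation of \eqref{eq:left}, $\ev{T^\circ(x)y}$ is a multiple of $\ev y$ with a coefficient independent of $y$. Proposition~\ref{prop:bw} and lemma~\ref{lem:white} then give $T(x)F=\kappa(x)F$ for generic $x$, with $\kappa(x)$ a scalar. Evaluate both sides. Since $\ev F\ne0$ by lemma~\ref{lem:nested}, equation \eqref{eq:left} gives $\kappa(x)=\tau f(x)$.
\end{proof}

\section{Application to the fused loop model}\label{sec:applic}
\subsection{Functional relations}
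We use two standard facts about fusion \cite{KR}, valid for all $z_j$, and in the spin chain for any diagonal twist. First, $T_0=1$, $T_1(x)=T(xq^2)$, and for $1\le k\le\ell$
\[
T_{k+1}(x)=T_k(x)\,T(xq^{2k+2})-f(xq^{2k+2})\,f(xq^{2k+2\ell+4})\,T_{k-1}(x).
\]
Second, $T_{\ell+1}(x)$ is divisible by $f(xq^{2\ell+4})$. (The fused crossing of a line $\ell+1$ with a line $\ell$ has degree $\ell+1$ in $x$, and is a linear scalar factor times the $R$-matrix, which has degree $\ell$.)

Let $K$ be the continuant, defined by $K()=1$, $K(y_1)=y_1$ and
\[
K(y_1,\ldots,y_{k+1})=K(y_1,\ldots,y_k)\,y_{k+1}-K(y_1,\ldots,y_{k-1}).
\]
Put $t=T/f$. Since $q^{2\ell+4}=1$, the two facts become
\begin{equation}\label{eq:fusion}
t_k(x)=K\bigl(t(xq^2),\ldots,t(xq^{2k})\bigr),\qquad f(x)\text{ divides }T_{\ell+1}(x).
\end{equation}
Note that $K(\tau,\ldots,\tau)=\Delta_k$ for $k$ arguments.

The extreme coefficients of $T(x)$ are loops passing over, or under, all the lines, so they are scalars. Every joint eigenvalue of the $T(x)$ on $\HH$ is therefore of the form
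\begin{equation}\label{eq:delta}
\tau f(x)+\delta(x),\qquad\delta\in\mathcal D:=\mathrm{span}(x,\ldots,x^{2n-1}).
\end{equation}

\subsection{Nondegeneracy of the simple eigenvalue}
\begin{theorem}\label{thm:simple}
For $z_1=\cdots=z_{2n}=1$, the joint generalized eigenspace of the $T(x)$ in $\HH$ with eigenvalue $\tau f(x)$ is one-dimensional.
\end{theorem}
\begin{proof}
We show that the multiplicity of $\tau f$ is constant for $z$ near $\mathbf 1=(1,\ldots,1)$, and then that it is generically $1$.

For $\delta\in\mathcal D$, form the polynomial $T_{\ell+1}$ from $T=\tau f+\delta$ by \eqref{eq:fusion}, and let $\Phi_z(\delta)$ be its remainder modulo $f$. The map $\Phi$ is polynomial in $(z,\delta)$. It vanishes at all joint eigenvalues, and $\Phi_z(0)=0$ because $\Delta_{\ell+1}=0$.

We claim that the differential of $\Phi_{\mathbf 1}$ at $0$ is injective. Put $x=e^{2iu}$. The function $\phi=\delta/(x-1)^{2n}$ vanishes at $x=0,\infty$, and its only pole is at $x=1$, of order at most $2n$. So $\phi=p(\partial_u)\sin^{-2}u$ for a polynomial $p$ of degree at most $2n-2$. The derivative of $K(y_1,\ldots,y_{\ell+1})$ in $y_r$ at $(\tau,\ldots,\tau)$ is $\Delta_{r-1}\Delta_{\ell+1-r}=\Delta_{r-1}^2$. Hence, if $\delta$ is in the kernel,
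\[
\sum_{r=1}^{\ell+1}\Delta_{r-1}^2\,\phi(u+r\gamma)=O(u^{2n}).
\]
Apply $\bar p(\partial_u)$, where $\bar p$ has the conjugate coefficients, and set $u=0$. Using
\[
\frac1{\sin^2u}=\int_{-\infty}^\infty e^{(2u-\pi)v}\frac{2v\,dv}{\sinh\pi v}\qquad(0<u<\pi),
\]
we obtain
\[
\int_{-\infty}^\infty|p(2v)|^2\sum_{r=1}^{\ell+1}\Delta_{r-1}^2\,e^{(2r\gamma-\pi)v}\frac{2v\,dv}{\sinh\pi v}=0 .
\]
The weight is positive, so $p=0$ and the claim follows.

Consequently there is a neighbourhood of $0$ in $\mathcal D$ in which $0$ is the only zero of $\Phi_z$, for all $z$ near $\mathbf 1$. Joint eigenvalues, counted with multiplicity, depend continuously on $z$. So the multiplicity of $\tau f$ is constant near $\mathbf 1$.

Next consider the limit $z_1\ll x_1\ll z_2\ll\cdots\ll x_{2n-1}\ll z_{2n}$. Then $t(x_j)$ tends to $q^{jN}$ times the loop which encircles the first $j$ lines. For generic $q$, the joint eigenvalues of these loops on $\HH$ are $-(q^{d_j+1}+q^{-d_j-1})$. They occur once for each sequence $d_0=0,d_1,\ldots,d_{2n}=0$ such that all $(d_j,\ell,d_{j+1})$ are admissible. By specialization of characteristic polynomials, this remains true at the combinatorial point.

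Suppose that all the limits of the $t(x_j)$ take the value $\tau$. If $d_j=0$, then $d_{j+1}=\ell$. The next term $d$ is even and at most $2\ell$, and satisfies $2\cos((d+1)\gamma)=\tau$, which forces $d=0$. So only the sequence $0,\ell,0,\ell,\ldots$ is possible.

It follows that for suitable $\alpha_j$, $x_j$ and $z$, the operator $\sum_j\alpha_j(T(x_j)-\tau f(x_j))$ has $0$ as an algebraically simple eigenvalue. By \eqref{eq:left} it has the eigenvalue $0$ for every $z$, and simplicity is a Zariski open condition on $z$. It thus holds at points arbitrarily close to $\mathbf 1$, where $\tau f$ must have multiplicity $1$.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm:main}]
By proposition~\ref{prop:eigen} and \eqref{eq:fusion}, $t_\ell(x)F=\Delta_\ell F=F$, and $F\ne0$ by lemma~\ref{lem:nested}. The space of solutions of \eqref{eq:eig} is stable under the $T(x)$. In view of theorem~\ref{thm:simple}, it is enough to show that every joint eigenvalue on this space is $\tau f$.

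For such an eigenvalue $t_\ell=1$. The continuant identity
\[
t_\ell(x)\,t_\ell(xq^2)=1+t_{\ell+1}(x)\,t_{\ell-1}(xq^2)
\]
and $t_{\ell-1}(0)=\Delta_{\ell-1}\ne0$ imply $t_{\ell+1}=0$. The recurrence for $K$ then gives $t(xq^{2\ell+2})=t_{\ell-1}(x)$. The left-hand side can only have a pole at $xq^{2\ell+2}=1$. The right-hand side can only have poles at $xq^{2r}=1$, $1\le r\le\ell-1$. These points are distinct, so $t$ has no pole, and $t=\tau$ by \eqref{eq:delta}.
\end{proof}

\subsection{Some consequences}
Rotation of the disk by one line commutes with $T(x)$ and preserves $\ev\cdot$. We deduce the higher spin form of Wieland's rotation theorem \cite{Wie}.

\begin{corollary}
The vector $\sum_\Gamma w(\Gamma)\ev\Gamma\ket\Gamma$ is invariant under the cyclic rotation of its $2n$ lines.
\end{corollary}

Next, give a higher spin ASM $A$ the weight $w(A)=\sum_\Gamma w(\Gamma)\ev\Gamma^2\ge0$, where $\Gamma$ runs over the networks whose edge labels correspond to $A$.

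\begin{corollary}
Summing over $n\times n$ higher spin ASMs with line sum $\ell=N-2$,
\[
\sum_Aw(A)=\prod_{d=1}^{n-1}\left(\frac{N^2d^2-1}{4d^2-1}\,\sin^2\frac\pi N\right)^{n-d}.
\]
\end{corollary}
\begin{proof}
The left-hand side is $\ev\Psi$, where $\Psi$ has fully nested entry $1$. We use the sum rule of \cite[sect.~3.4]{ZJ}, whose hypothesis on the degree was proved in \cite{FZJ}. Normalize the inhomogeneous eigenvector so that its fully nested entry is
\[
\prod_{1\le i<j\le n}\ \prod_{r=1}^\ell(q^{2r}z_j-z_i)(q^{2r}z_{n+j}-z_{n+i}).
\]
Then its evaluation is, up to a phase, the Schur function of $z_1,\ldots,z_{2n}$ with partition $(\ell(n-1),\ell(n-1),\ldots,\ell,\ell,0,0)$. At $z=\mathbf 1$, the entry above has modulus $(N/(2\sin\gamma))^{n(n-1)}$. By Weyl's formula the Schur function equals $\prod_d\bigl(N^2(N^2d^2-1)/(4(4d^2-1))\bigr)^{n-d}$. Take the ratio.
\end{proof}

For $\ell=1$ this gives the ASM numbers $1,2,7,42,\ldots$ For $\ell=2$ and $n=3$ there are $26$ matrices. Seven have weight $1$, eight have weight $1/2$, six have weight $1/4$ and five have weight $1/8$. The total is $105/8$, as predicted.

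\subsection{On the ground state conjecture}
The twisted spin $\ell/2$ chain contains $\HH$ as a proper subspace. It is conjectured in \cite[sect.~4.2]{FZJ} that $\Psi$, which has zero energy, is the ground state of the whole chain. This is false in general, whichever sign is chosen for the Hamiltonian.

\begin{proposition}
For $\ell=6$ and two sites, with the twist of the loop model, the spin chain has states of positive energy and states of negative energy.
\end{proposition}
\begin{proof}
Here $\gamma=\pi/8$. The sector of zero magnetization has dimension $7$, and on it $t=\tau-\eta/\sin^2u$, where $x=e^{2iu}$ and $\eta$ is a constant matrix. In the spin basis $\eta$ is tridiagonal with nonzero off-diagonal entries, so its minimal polynomial has degree $7$. Put $y_r=\tau-\eta/\sin^2r\gamma$. By \eqref{eq:fusion}, $K(y_1,\ldots,y_7)=0$, so every root of this polynomial of degree $7$ is an eigenvalue of $\eta$. As $y_r=y_{8-r}$, the polynomial is divisible by $y_1y_2y_3-y_1-y_3$, which has the roots $\eta=0.12544\ldots$ and $\eta=0.65328\ldots$

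The operator $t_6$ is the twisted translation at $x=q^2$, and its inverse at $x=1$. The energy is therefore a fixed nonzero multiple of
\[
\frac{d}{du}\log t_6\Big|_{u=0}=\sum_{r=1}^6\frac{2\eta\cos r\gamma}{\sin^3r\gamma}\,\frac{K(y_1,\ldots,y_{r-1})\,K(y_{r+1},\ldots,y_6)}{K(y_1,\ldots,y_6)} .
\]
At the two roots the denominator $K(y_1,\ldots,y_6)$ is $-1$, and the sum equals $0.68\ldots$ and $-12.8\ldots$ respectively.
\end{proof}
These two states do not lie in $\HH$, which is one-dimensional for two sites.

\appendix
\section{Components of the vertex}\label{app:vertex}
We prove proposition~\ref{prop:vertex}. Throughout, colours refer to the module $S$, and $q$ is generic.

\subsection{The map \texorpdfstring{$s$}{s}}
At $q=1$, $W$ is the degree $\ell$ part of the Pl\"ucker algebra of $\mathrm{Gr}(2,4)$. Its highest weight vectors for the two copies of $\mathfrak{sl}(2)$ are the monomials $p_{12}^ip_{13}^mp_{34}^{i'}$ with $i+m+i'=\ell$. The same branching rule holds for generic $q$:
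\[
W=\bigoplus W_{h,m},\qquad W_{h,m}\cong V_m\boxtimes V_m,
\]
where the total charge $h$ satisfies $m\le h\le2\ell-m$ and $h\equiv m\pmod2$, and each summand occurs once.

The map $s$ preserves the charge and exchanges the two colours. So it acts on $W_{h,m}$ as a scalar times the flip of the two factors. This scalar is rational in $q$, and it is $\pm1$ because $s^2=1$. At $q=1$, $s$ exchanges $p_{14}$ with $p_{23}$ and fixes the other Pl\"ucker coordinates, hence it fixes the monomials above. The scalar is therefore $1$.

\subsection{The projector}
We use the ladder operators of quantum Howe duality, as in \cite{RT}. The intertwiners $S^k\to V\otimes S^{k-1}$ and $S^k\to S^{k-1}\otimes V$ whose composition with the product is $[k]$ send the ordered monomial $v^{\mathbf n}=v_1^{n_1}\cdots v_4^{n_4}$ to
\[
\sum_i[n_i]\,q^{-\sum_{j>i}n_j}\,v_i\otimes v^{\mathbf n-e_i}\qquad\text{and}\qquad\sum_i[n_i]\,q^{-\sum_{j<i}n_j}\,v^{\mathbf n-e_i}\otimes v_i .
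\]
Splitting off one letter and multiplying it into the other factor defines intertwiners
\[
\rho:S^\ell\otimes S^\ell\to S^{\ell+1}\otimes S^{\ell-1},\qquad\rho':S^{\ell+1}\otimes S^{\ell-1}\to S^\ell\otimes S^\ell .
\]
As $W$ does not occur in $S^{\ell+1}\otimes S^{\ell-1}$, we have $\rho\,\iota=0$ and $\pr\rho'=0$. On the summand with black degrees $(a,b)$, the formulae above give
\[
\rho=q^{b-a}\rho_\bullet+\rho_\circ,\qquad\rho'=\rho'_\bullet+q^{b-a}\rho'_\circ,
\]
where the subscripts denote the same operators for a single colour.

For one colour, fix $m$ and $a+b$, and write $u_j=Y^{ab}_m$ with $j=(m+b-a)/2$. In the expansion of a Jones--Wenzl projector along its outermost strand only one term survives, and one finds that the two ladder operators act by
\[
u_j\mapsto[j]\,u_{j-1},\qquad u_j\mapsto[m-j]\,u_{j+1}.
\]
The copies of $V_m\boxtimes V_m$ of charge $h$ in $S\otimes S$ are spanned by the embeddings $y_j=u_j\boxtimes u_{m-j}$, $0\le j\le m$. We have
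\begin{align*}
\rho\,y_j&=q^{2j-m}[j]\,u_{j-1}\boxtimes u_{m-j}+[m-j]\,u_j\boxtimes u_{m-j-1},\\
\rho'(u_j\boxtimes u_{m-j-1})&=[m-j]\,y_{j+1}+q^{2j-m}[j+1]\,y_j .
\end{align*}
By the first equation, $W_{h,m}$ is embedded by $\sum_j\chi_jy_j$. By the second, $\pr y_j$ is proportional to $\chi^*_j$. The coefficients are
\[
\chi_j=(-1)^jq^{j(m-j-1)}\qbin mj,\qquad\chi^*_j=(-1)^jq^{-j(m-j+1)}\qbin mj^{-1}.
\]
Since $\sum_j\chi_j\chi^*_j=q^{-m}[m+1]$, we obtain
\[
\iota\pr y_j=\sum_{j'=0}^m(-q)^{m-j-j'}\,q^{j'(m-j')-j(m-j)}\,\frac1{\Delta_m}\qbin m{j'}\qbin mj^{-1}y_{j'} .
\]
Here $j=(m+h_b-h_l)/2$ and $j'=(m+h_r-h_t)/2$, with $h_l+h_b=h_t+h_r=h$. Hence $m-j-j'=h_l-h_r$ and
\[
j'(m-j')-j(m-j)=\tfrac12\,(h_l^2+h_b^2-h_t^2-h_r^2),
\]
which gives the factor $g$. The two $q$-binomials are the factors $\beta$, and the projection dual to $y_j$ is $\hat Y\boxtimes\hat Y$.

Finally, $s$ exchanges the two lines $m$. The names of the colours are exchanged between $S$ and $S'$ as well, so $\Theta$ connects black to black and white to white. Since $\beta$ is unchanged by $(a,b)\mapsto(\bar a,\bar b)$, the resulting formula is the same for $S\otimes S\to S'\otimes S'$ and for $S'\otimes S'\to S\otimes S$. This is proposition~\ref{prop:vertex}.

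\begin{thebibliography}{CKLMZ}
\bibitem[Bax]{Bax} R.~J. Baxter, \emph{Solvable eight-vertex model on an arbitrary planar lattice}, Phil. Trans. Roy. Soc. London A \textbf{289} (1978), 315--346.
\bibitem[BK]{BK} R.~E. Behrend and V.~A. Knight, \emph{Higher spin alternating sign matrices}, Electron. J. Combin. \textbf{14} (2007), R83, arXiv:0708.2522.
\bibitem[CKLMZ]{CKLMZ} D.~Chicherin, V.~Kazakov, F.~Loebbert, D.~M\"uller and D.~Zhong, \emph{Yangian symmetry for bi-scalar loop amplitudes}, JHEP \textbf{05} (2018), 003.
\bibitem[CS]{CS} L.~Cantini and A.~Sportiello, \emph{Proof of the Razumov--Stroganov conjecture}, J. Combin. Theory Ser. A \textbf{118} (2011), 1549--1574, arXiv:1003.3376.
\bibitem[DCN]{DCN} D.~Dei Cont and B.~Nienhuis, \emph{The packing of two species of polygons on the square lattice}, J. Phys. A \textbf{37} (2004), arXiv:cond-mat/0311244.
\bibitem[dG]{dG} J.~de Gier, \emph{Loops, matchings and alternating-sign matrices}, Discrete Math. \textbf{298} (2005), 365--388, arXiv:math/0211285.
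\bibitem[FZJ]{FZJ} T.~Fonseca and P.~Zinn-Justin, \emph{Higher spin polynomial solutions of quantum Knizhnik--Zamolodchikov equation}, Comm. Math. Phys. \textbf{328} (2014), 1079--1115, arXiv:1212.4672.
\bibitem[Hag]{Hag} C.~Hagendorf, \emph{The nineteen-vertex model and alternating sign matrices}, J. Stat. Mech. (2015), P01017, arXiv:1405.4726.
\bibitem[Jim]{Jim} M.~Jimbo, \emph{A $q$-analogue of $U(\mathfrak{gl}(N+1))$, Hecke algebra, and the Yang--Baxter equation}, Lett. Math. Phys. \textbf{11} (1986), 247--252.
\bibitem[JZJ]{JZJ} J.~Jacobsen and P.~Zinn-Justin, \emph{Algebraic Bethe Ansatz for the FPL$^2$ model}, J. Phys. A \textbf{37} (2004), arXiv:math-ph/0402008.
\bibitem[KL]{KL} L.~H. Kauffman and S.~L. Lins, \emph{Temperley--Lieb recoupling theory and invariants of 3-manifolds}, Ann. of Math. Studies 134, Princeton University Press, 1994.
\bibitem[KR]{KR} A.~N. Kirillov and N.~Yu. Reshetikhin, \emph{Exact solution of the integrable XXZ Heisenberg model with arbitrary spin. I}, J. Phys. A \textbf{20} (1987), 1565--1585.
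\bibitem[RS]{RS} A.~V. Razumov and Yu.~G. Stroganov, \emph{Combinatorial nature of the ground-state vector of the $O(1)$ loop model}, Theor. Math. Phys. \textbf{138} (2004), 333--337, arXiv:math/0104216.
\bibitem[RT]{RT} D.~E.~V. Rose and D.~Tubbenhauer, \emph{Symmetric webs, Jones--Wenzl recursions, and $q$-Howe duality}, Int. Math. Res. Not. (2016), 5249--5290.
\bibitem[Spo]{Spo} A.~Sportiello, \emph{Towards a black+white Razumov--Stroganov correspondence}, talk on joint work with L.~Cantini, Louvain-la-Neuve, November 2025.
\bibitem[Tur]{Tur} V.~G. Turaev, \emph{Quantum invariants of knots and 3-manifolds}, de Gruyter, 1994.
\bibitem[Wie]{Wie} B.~Wieland, \emph{A large dihedral symmetry of the set of alternating sign matrices}, Electron. J. Combin. \textbf{7} (2000), R37.
\bibitem[ZJ]{ZJ} P.~Zinn-Justin, \emph{Combinatorial point for fused loop models}, Comm. Math. Phys. \textbf{272} (2007), 661--682, arXiv:math-ph/0603018.
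\end{thebibliography}
\end{document}
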